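# The sharp dispersive time scale for two-dimensional gravity water waves in finite depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional gravity water waves over a flat bottom, with smooth localized data of size $\epsilon$. We prove that the solution exists and obeys the linear Airy-type decay bounds up to time $c\,\epsilon^{-3}$. The previous lifespan bound was $c\,\epsilon^{-2}$. We also prove that, for every profile of positive mass, these decay bounds fail by time $C\epsilon^{-3}$. The main tool is the nonlinear vector field that Ifrim and Saut constructed for the Intermediate Long Wave equation, which we extend to systems and to cubic order.

## 1. Introduction

An irrotational ideal fluid occupies $\{-1<z<\eta(t,x)\}$, $x\in\mathbb R$, with unit gravity and no surface tension. Let $\phi$ be the velocity potential and $\psi$ its trace on the surface. Put $w=\psi_x$ and $K(\eta)w=\int_{-1}^{\eta}\phi_x\,dz$. The Dirichlet–Neumann operator maps $\psi$ to $-\partial_xK(\eta)w$, so the Zakharov–Craig–Sulem equations read
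$$
\eta_t+\partial_xK(\eta)w=0,\qquad
w_t+\partial_x\Big(\eta+\frac{w^2}{2}-\frac{(\eta_xw-\partial_xK(\eta)w)^2}{2(1+\eta_x^2)}\Big)=0. \tag{1.1}
$$
For $t\ge0$ let
$$
\kappa=(1+t)^{-1/3},\qquad Z=\min\big\{1+\kappa\,\big||x|-t\big|,\ \kappa^{-2}\big\}.
$$
Localized linear waves of size $\epsilon$ have Airy fronts at $x=\pm t$ and satisfy
$$
|\eta|+|w|\le C\epsilon\,\kappa Z^{-1/4},\qquad |\eta_x|+|w_x|\le C\epsilon\,\kappa^2Z^{1/4}. \tag{1.2}
$$
We determine how long this behavior lasts for the nonlinear problem.

**Theorem 1.** There is an integer $s_0$ such that, for every sufficiently large integer $n$, there are $c_*,C,\epsilon_*>0$ with the following property. If
$$\|\langle x\rangle(\eta_0,w_0)\|_{H^{n+s_0}}\le\epsilon\le\epsilon_*,$$
then the solution of (1.1) exists on $[0,c_*\epsilon^{-3}]$. On this interval it satisfies $\|(\eta,w)\|_{H^n}\le C\epsilon$ and (1.2).

**Theorem 2.** Let $\eta_*,w_*$ be Schwartz functions with $\int\eta_*+|\int w_*|>0$. For every $C$ there is $\tau_*$ such that, for all small $\epsilon$, the solution with data $\epsilon(\eta_*,w_*)$ violates (1.2) at some time $t\le\tau_*\epsilon^{-3}$ in its interval of existence.

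Theorem 2 concerns decay and does not assert that the solution breaks down. We have not optimized $n$.

### Previous results

Small localized solutions are global in infinite depth [IP, AD, IT1], and over a flat bottom in three dimensions [Wa]. Problem (1.1) is different: waves decay only like $t^{-1/3}$, the normal form is singular at zero frequency, and small solitary waves exist.

To my knowledge, the best lifespan for (1.1), even for localized data, was the bound $c\,\epsilon^{-2}$ of Harrop-Griffiths, Ifrim and Tataru [HIT]. Their result needs no localization and gives no decay. The KdV approximation theorems [Cr, SW] concern long-wave data $\epsilon^2f(\epsilon x)$ and do not cover data $\epsilon f(x)$.

For KdV itself, Ifrim, Koch and Tataru [IKT] proved dispersive decay up to time $c\,\epsilon^{-3}$, using the scaling symmetry and the conservation laws. For the Intermediate Long Wave equation, which has no scaling symmetry, Ifrim and Saut [IS] reached $c\,\epsilon^{-2}$ and conjectured $c\,\epsilon^{-3}$. For the Whitham equation, Ehrnström and Wang [EW] proved the lifespan $c\,\epsilon^{-2}$.

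### Method

Let $L$ be the weight $x$ transported by the linear flow. The idea of [IS] is to replace $Lu$ by $Lu+t\,b(u,u)$, where $b$ is built from the quotient $(\xi\cdot\nabla\Phi)/\Phi$ and $\Phi$ is the resonance function. This quotient is smooth although $1/\Phi$ is not.

We show that the quotient is smooth for all interactions of left- and right-moving water waves. We also show that its symmetries make the leading cubic error vanish on the space-time resonant set, in the sense of [GMS]. A cubic correction then removes this error; [IT2] has a related correction for cubic equations.

The estimates use a Besov variant of the norms of [IKT], normal forms [Sh] written in terms of a primitive of the solution as in [Ta, IS], and a modified energy [HITW]. The high-order energy estimate is quoted from [HIT].

## 2. Preliminaries

Let $D=-i\partial_x$, $c(\xi)=\sqrt{\tanh\xi/\xi}$ and $\omega(\xi)=\xi c(\xi)$. For the real unknown $u=(u^+,u^-)$, where $u^\sigma=\eta+\sigma c(D)w$, the system (1.1) becomes
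$$
\mathcal Pu=\partial_xF(u),\qquad \mathcal P=\partial_t+i\Omega,\qquad \Omega=\operatorname{diag}(\sigma\omega(D)), \tag{2.1}
$$
with $F$ at least quadratic. The operator $L=x-t\operatorname{diag}(\sigma\omega'(D))$ commutes with $\mathcal P$.

### 2.1. Symbols

Let $\mathcal O$ be the algebra of smooth functions on $\mathbb R^N$ all of whose derivatives grow at most polynomially. Call $a\in\mathcal O$ a *unit* if $|a|$ is bounded below by an inverse polynomial; then $1/a\in\mathcal O$. By Taylor's formula, an element of $\mathcal O$ that vanishes on the kernel of a nonzero linear form is divisible in $\mathcal O$ by that form.

A family $a^\sigma_{\sigma_1\dots\sigma_N}\in\mathcal O$ defines the operator
$$
a(f_1,\dots,f_N)^\sigma=\sum_{\sigma_j=\pm}\int e^{ix\xi}a^\sigma_{\sigma_1\dots\sigma_N}(\xi_1,\dots,\xi_N)\prod_j\widehat{f_j^{\sigma_j}}(\xi_j)\,d\xi_j,\qquad \xi=\sum_j\xi_j,
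$$
where $f=\int e^{ix\xi}\hat f\,d\xi$. For a large even integer $\ell$, the symbol $a\prod\langle\xi_j\rangle^{-\ell}$ has an integrable kernel. Therefore
$$
\|a(f_1,\dots,f_N)\|_{W^{s,p}}\lesssim\prod_j\|f_j\|_{W^{s+\ell,p_j}},\qquad \frac1p=\sum_j\frac1{p_j},\quad 1\le p,p_j\le\infty. \tag{2.2}
$$
We call $a$ *symmetric* if it is invariant under permutations of the pairs $(\sigma_j,\xi_j)$.

### 2.2. The nonlinearity

Let $\rho$ be any of the weights $\langle x\rangle/\langle\delta x\rangle$ with $0\le\delta\le1$, or $\langle x-x_0\rangle^{-1}$. Constants will be uniform in $\rho$. Throughout, $s_0$ is a sufficiently large absolute integer.

**Lemma 3.** We have $F=q(u,u)+F_3$ and $F_3=p(u,u,u)+F_4$, where $q,p\in\mathcal O$ are symmetric, real and even, and $q^+_{++}(0,0)=-3/8$. Put $F_2=F$. If $\|u\|_{W^{s+s_0,\infty}}$ is small, then for $j=2,3,4$,
$$
\|\rho F_j\|_{H^s}\lesssim\|u\|_{W^{s+s_0,\infty}}^{j-1}\|\rho u\|_{H^{s+s_0}},\qquad \|F_j\|_{W^{s,\infty}}\lesssim\|u\|_{W^{s+s_0,\infty}}^{j}. \tag{2.3}
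$$
If $\|u\|_{H^{2s+s_0}}$ is small, then
$$
\|\rho F\|_{H^s}\lesssim\|\rho u\|_{H^{s_0}}. \tag{2.4}
$$

*Proof.* Consider a multiplier, possibly operator-valued, whose symbol is bounded and has an integrable fourth derivative. It is bounded on $L^2$, and its kernel is $O(|x|^{-4})$ away from zero. Since $\rho(x)\lesssim\langle x-x'\rangle\rho(x')$, it is bounded on $\rho^{-1}H^s$ and on $\rho^{-2}H^s$. This applies to $c(D)$, to $\langle D\rangle^{-1}c(D)^{-1}$, and to $e^{-it\Omega}$ for bounded $t$.

Flatten the domain by the map $(x,z)\mapsto(x,z+(1+z)\eta)$, $-1<z<0$. The gradient $V$ of the transformed potential satisfies $\int(I+Q)V\cdot\nabla\varphi=0$ for all $\varphi\in H^1$ vanishing at $z=0$, where
$$
I+Q=\begin{pmatrix}1+\eta&-(1+z)\eta_x\\-(1+z)\eta_x&\dfrac{1+(1+z)^2\eta_x^2}{1+\eta}\end{pmatrix}.
$$
Let $\Pi$ be the orthogonal projection onto these gradients $\nabla\varphi$. Since $V-(w,0)$ lies in its range,
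$$
V=\sum_{j\ge0}(-\Pi Q)^j(I-\Pi)(w,0),\qquad K(\eta)w=\int_{-1}^0\big((I+Q)V\big)_1\,dz. \tag{2.5}
$$
The operator $\Pi$ is a multiplier in $x$ with symbol $d_\xi(d_\xi^*d_\xi)^{-1}d_\xi^*$ acting on $L^2(-1,0)^2$, where $d_\xi=(i\xi,\partial_z)$. Poincaré's inequality gives $\langle\xi\rangle\|\varphi\|\lesssim\|d_\xi\varphi\|$, and hence $\|\partial_\xi^j\Pi\|\lesssim\langle\xi\rangle^{-j}$. So $\Pi$ is bounded on the weighted spaces, and the homogeneous terms of (2.5) have symbols in $\mathcal O$.

Multiplication by $\eta$ or $\eta_x$ has norm $O(\|\eta\|_{W^{s+1,\infty}})$ on $\rho^{-1}H^s$. Thus the part of $K(\eta)w$ of degree at least $j$ has weighted norm $\lesssim\|\eta\|_{W^{s+1,\infty}}^{j-1}\|\rho w\|_{H^s}$. Taking $\rho=\langle x-x_0\rangle^{-1}$ and using Sobolev embedding gives the corresponding $W^{s-1,\infty}$ bound, also for $j=1$. The product rule in (1.1) now gives (2.3).

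Every term of $F$ has at least two factors. Putting one weight on each of two factors gives $\|\rho^2F\|_2\lesssim\|\rho u\|_{H^{s_0}}^2$. Interpolation on unit intervals and Cauchy–Schwarz give $\|\rho F\|_{H^s}^2\lesssim\|\rho^2F\|_2\|F\|_{H^{2s}}$. This proves (2.4).

The symbols are real and even because $F$ is real and commutes with $u(x)\mapsto u(-x)$. At zero frequency the quadratic part of $F^+$ is $-\eta w-w^2/2$, which equals $-\frac38(u^+)^2$ when $u^-=0$. ∎

### 2.3. The energy estimate

We quote the following from [HIT]. Let $\alpha+W(\alpha)$ be the conformal parametrization of the surface. Let $\mathbf W=W_\alpha$, and let $R$ be the trace of $\phi_x-i\phi_z$ in this parametrization. Set
$$
A=\|\mathbf W\|_\infty+\Big\|\frac{\mathbf W}{1+\mathbf W}\Big\|_\infty+\|\langle D\rangle^{1/2}R\|_{L^\infty\cap B^0_{\infty,2}},\qquad B=\|\langle D\rangle^{1/2}\mathbf W\|_{\rm bmo}+\|\langle D\rangle R\|_{\rm bmo},
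$$
and $\mathbf N_j=\|(\mathbf W,R)\|_{H^{j-1}\times H^{j-1/2}}$.

* If $\eta$ is small in $H^j$, $j\ge2$, the parametrization exists and $\|\mathbf W\|_{H^{j-1}}\approx\|\eta\|_{H^j}$.
* The equations are locally well posed for $\mathbf N_3$ small. Higher regularity persists, and the solution continues while $A$ and $\int B\,dt$ stay finite.
* (Cubic energy estimate.) For each $j\ge1$ there is a functional $E^{j,(3)}$ such that, while $A\ll1$,
$$
E^{j,(3)}=E_0(\partial^{j-1}\mathbf W,\partial^{j-1}R)+O(A)\mathbf N_j^2,\qquad \frac{d}{dt}E^{j,(3)}\lesssim AB\,\mathbf N_j^2.
$$
Here $E_0(f,g)\approx\|\tanh(D)(f,g)\|^2_{L^2\times H^{1/2}}$ is the linear energy.

**Proposition 4.** Let $n$ be large and $\|(\eta_0,w_0)\|_{H^{n+s_0}}\le\epsilon\ll1$. The solution continues in $C_tH^n$, with $\|(\eta,w)\|_{H^n}+\|u\|_{H^n}\le C_n\epsilon$, as long as
$$
\epsilon^{2/3}\int_0^t\|(\eta,w)\|_\infty^{4/3}\,dt'\le1. \tag{2.6}
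$$

*Proof.* Let $\mathbf N=\mathbf N_{n+2}$. The conserved Hamiltonian controls the low frequencies of $(\mathbf W,R)$. Adding it to $\sum_{j\le n+2}E^{j,(3)}$ gives a functional comparable to $\mathbf N^2$, with derivative $\lesssim AB\,\mathbf N^2$.

With $X=\alpha+\operatorname{Re}W$ we have
$$
\mathbf W=(D\coth D+i\partial_\alpha)(\eta\circ X),\qquad R=(\phi_x-i\phi_z)\circ X.
$$
On the surface, $\phi_z=(\eta_xw-\partial_xK(\eta)w)/(1+\eta_x^2)$ and $\phi_x=w-\eta_x\phi_z$. The chain rule and the bounds for $K$ give $\mathbf N(0)\lesssim\epsilon$. While $\mathbf N$ is small, they also give
$$\|(\eta,w)\|_{H^{n+1}}\lesssim\mathbf N,\qquad \|(\mathbf W,R)\|_{W^{3,\infty}}\lesssim\|(\eta,w)\|_{W^{s_0,\infty}}.$$
By Sobolev embedding and interpolation,
$$
A+B\lesssim\|(\mathbf W,R)\|_{W^{3,8}}\lesssim\|(\eta,w)\|_{W^{s_0,\infty}}^{3/4}\mathbf N^{1/4}\lesssim\|(\eta,w)\|_\infty^{2/3}\mathbf N^{1/3}.
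$$
For large $n$ the same argument works with $2/3$ replaced by $7/10$, and this gives $AB\lesssim\|(\eta,w)\|_\infty^{7/5}\mathbf N^{3/5}$. Conservation of the Hamiltonian gives $\|(\eta,w)\|_{H^{-1/2}}\lesssim\epsilon$, and hence $\|(\eta,w)\|_\infty\lesssim\mathbf N$.

To obtain a constant independent of the bootstrap, we apply these bounds with the right side of (2.6) read as a small constant $c_n>0$; this is the form in which (2.6) is meant from now on. Assume $\mathbf N\le C'\epsilon$ with $C'$ large. Then $\int AB\,dt\lesssim (C')^{2/3}c_n\le1$ for $c_n$ small. Gronwall's inequality improves the assumption, and a continuity argument concludes. ∎

If $\|(\eta,w)\|_\infty\lesssim\epsilon\kappa$ and $t\lesssim\epsilon^{-3}$, the left side of (2.6) is $O(\epsilon^{1/3})$, so it is less than $c_n$ for small $\epsilon$. This is the only situation in which we use Proposition 4.

For the data of Theorem 1, apply Duhamel's formula, (2.4) and Gronwall's inequality with $\rho=\langle x\rangle/\langle\delta x\rangle$, and let $\delta\to0$. This shows that $\langle x\rangle u\in C_tH^{\lfloor n/3\rfloor}$ as long as Proposition 4 applies. In particular
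$$U=\int_{-\infty}^xu$$
is bounded and satisfies $\mathcal PU=F$.

## 3. The nonlinear vector field

For each choice of signs put
$$
\Phi=\sigma\omega(\xi)-\sum_j\sigma_j\omega(\xi_j),\qquad \Delta_j=(\partial_j-\partial_1)\Phi=\sigma_1\omega'(\xi_1)-\sigma_j\omega'(\xi_j),\qquad E=\sum_j\xi_j\partial_j,
$$
where $\partial_j=\partial_{\xi_j}$. Write $f=(f_1,\dots,f_N)$. Then
$$
\mathcal Pa(f)=(i\Phi a)(f)+\sum_ja(\dots,\mathcal Pf_j,\dots). \tag{3.1}
$$
Integration by parts in $\xi_j$ gives $La(f)=a(\dots,Lf_j,\dots)+(i\partial_ja-ta\,\partial_j\Phi)(f)$ for each $j$. Consequently
$$
t(\Delta_ja)(f)=a(\dots,Lf_j,\dots)-a(Lf_1,\dots)+\big(i(\partial_j-\partial_1)a\big)(f), \tag{3.2}
$$
$$
L\partial_xa(f)=\sum_ja(\dots,L\partial_xf_j,\dots)-(Ea+ita\,E\Phi)(f). \tag{3.3}
$$
Identities (3.1) and (3.3) also hold with entries $U$. To see this, multiply $U$ by a cutoff $\chi(\delta x)$ and use dominated convergence in the kernel representation.

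**Lemma 5.**

(a) The function $\omega'$ is positive, and $\omega'$ and $\omega''/\xi$ are units. If $\sigma_j\ne\sigma_1$, then $\Delta_j$ is a unit. Otherwise $\Delta_j$ is a unit times $\xi_1^2-\xi_j^2$.

(b) Let $N=2$ and $(\sigma_0,\xi_0)=(\sigma,-\xi)$. If the three signs agree, $\Phi$ is a unit times $\xi_0\xi_1\xi_2$. If $\sigma_j$ differs from the other two, $\Phi$ is a unit times $\xi_j$.

(c) For $N=2$, the symbols $\xi\xi_1\xi_2/\Phi$ and $\beta=E\Phi/\Phi$ are even and belong to $\mathcal O$. Moreover, $\beta$ is invariant under permutations of the three pairs $(\sigma_j,\xi_j)$, $j=0,1,2$.

*Proof.* With $T=\tanh$ and $\xi>0$, we have $\omega'>0$ and
$$\omega''=\frac{\xi T''}{2\omega}-\frac{(T-\xi T')^2}{4\omega^3}<0.$$
Also $\omega=\xi-\xi^3/6+O(\xi^5)$ at zero, and $\omega-\sqrt\xi$ decays exponentially with its derivatives at $+\infty$. This gives the first claim of (a). The rest follows from $\omega'(\xi_1)-\omega'(\xi_j)=\int_{|\xi_j|}^{|\xi_1|}\omega''$.

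For (b), write $\Phi=-\sum_{j=0}^2\sigma_j\omega(\xi_j)$. For equal signs, $\Phi$ vanishes when any $\xi_j$ does, so it is divisible by their product. To bound the quotient below we may assume by symmetry that $\xi_1,\xi_2\ge0$, and use
$$|\Phi|=\int_0^{\xi_1}\!\!\int_0^{\xi_2}|\omega''(s+s')|\,ds'ds.$$
For unequal signs we may assume $j=0$. Then $\Phi=\sigma\xi\big(c(\xi)+\int_0^1\omega'(s\xi-\xi_2)\,ds\big)$, and the bracket is at least $c(\xi)$.

Part (c) follows from (b), since $E$ acts on a homogeneous polynomial as multiplication by its degree. ∎

Following [IS], put $b=\beta q$. Let $S$ be the symmetric symbol defined by
$$
S(u,u,u)=2b(u,\partial_xq(u,u))-2q(u,\partial_xb(u,u))-(ip\,E\Phi)(u,u,u).
$$
It is odd and purely imaginary. The term $tS(u,u,u)$ is the main error left by the quadratic correction. The next lemma removes it.

**Lemma 6.** There are $b_3,e_2,e_3\in\mathcal O$, with $b_3$ real and even, such that
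$$S+i\Phi b_3=e_2\Delta_2+e_3\Delta_3.$$

*Proof.* If the input signs are not all equal, some $\Delta_j$ is a unit and we take $b_3=0$. So assume $\sigma_1=\sigma_2=\sigma_3$.

Divide any $g\in\mathcal O$ with remainder by $\xi_2\mp\xi_1$ and by $\xi_3\mp\xi_1$. This gives
$$g=g_0+(\xi_2^2-\xi_1^2)g_2+(\xi_3^2-\xi_1^2)g_3,$$
with $g_0$ affine in each of $\xi_2,\xi_3$. If $g$ vanishes on the four lines $|\xi_1|=|\xi_2|=|\xi_3|$, then $g_0=0$. By Lemma 5(a), it therefore suffices to find an even, imaginary $a\in\mathcal O$ with $S=a\Phi$ on these lines. We then take $b_3=ia$.

*Case $\sigma=\sigma_1$.* On the three lines given by the permutations of $(-\zeta,\zeta,\zeta)$ we have $\Phi=E\Phi=0$. We claim that $S=0$ there too. Before symmetrization, the first two terms of $S$ have the symbol
$$
2i(\xi_2+\xi_3)\sum_{\tau=\pm}q^\sigma_{\sigma\tau}(\xi_1,\xi_2+\xi_3)\,q^\tau_{\sigma\sigma}(\xi_2,\xi_3)\big[\beta^\sigma_{\sigma\tau}(\xi_1,\xi_2+\xi_3)-\beta^\tau_{\sigma\sigma}(\xi_2,\xi_3)\big].
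$$
On two of the lines $\xi_2+\xi_3=0$. At $(-\zeta,\zeta,\zeta)$ the two values of $\beta$ correspond to the triples
$$\{(\sigma,-\zeta),(\sigma,-\zeta),(\tau,2\zeta)\}\quad\text{and}\quad\{(\tau,-2\zeta),(\sigma,\zeta),(\sigma,\zeta)\}.$$
They are equal by Lemma 5(c), which proves the claim.

The three lines span $\mathbb R^3$, so $\nabla S(0)=0$. Since $S$ is odd, it vanishes to third order at zero. By Lemma 5(b), applied to $(\zeta,\zeta)$ and to $(\zeta,2\zeta)$, the function $\Phi(\zeta,\zeta,\zeta)=\sigma(\omega(3\zeta)-3\omega(\zeta))$ is a unit times $\zeta^3$. So we may take $a=(S/\Phi)(\xi_1,\xi_1,\xi_1)$.

*Case $\sigma=-\sigma_1$.* Now $\Phi(\zeta,\zeta,\zeta)=3\sigma\zeta(c(3\zeta)+c(\zeta))$ and $\Phi(-\zeta,\zeta,\zeta)=2\sigma\zeta c(\zeta)$. Hence
$$a_1(\zeta)=(S/\Phi)(\zeta,\zeta,\zeta),\qquad a_2(\zeta)=(S/\Phi)(-\zeta,\zeta,\zeta)$$
are even elements of $\mathcal O$. By symmetry, the linear parts of $S$ and $\Phi$ are multiples of $\xi_1+\xi_2+\xi_3$, so $a_1(0)=a_2(0)$. We take
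$$
a=a_2(\xi_1)+\frac{a_1(\xi_1)-a_2(\xi_1)}{4\xi_1^2}(\xi_1+\xi_2)(\xi_1+\xi_3).\qquad∎
$$

We now symmetrize $b_3$, which changes neither $b_3(u,u,u)$ nor $(\Phi b_3)(u,u,u)$. Our vector field is
$$
v=Lu+t\,b(u,u)+t\,b_3(u,u,u). \tag{3.4}
$$
Apply (3.1) and (3.3), using $L\partial_x=\partial_xL-1$. The quadratic terms with a factor $t$ cancel, because $\Phi b=qE\Phi$. With $d=b-(E+2)q$ we obtain
$$
G:=\mathcal Pv=2q(u,v_x)+d(u,u)+\mathcal R, \tag{3.5}
$$
where
$$
\begin{aligned}
\mathcal R={}&t(e_2\Delta_2+e_3\Delta_3)(u,u,u)+3p(u,u,\partial_xLu)+(b_3-(E+3)p)(u,u,u)\\
&+2t\,b(u,\partial_xF_3)+3t\,b_3(u,u,F_x)-2t\,q(u,\partial_xb_3(u,u,u))+L\partial_xF_4.
\end{aligned} \tag{3.6}
$$
By (3.2), the first line of (3.6) is a sum of terms $a(u,u,Lu)$ and $a(u,u,u)$ with $a\in\mathcal O$ and no factor $t$.

We also need two normal form variables. Put $m=q\,\xi\xi_1\xi_2/\Phi$ and $\tilde m=d\,\xi\xi_1\xi_2/\Phi$, and set
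$$
\tilde u=u+m(U,U),\qquad \tilde v=v_x+2m(U,v)+\tilde m(U,U).
$$
By (3.1),
$$
\mathcal P\tilde u=\partial_xF_3+2m(U,F),\qquad \mathcal P\tilde v=\mathcal R_x+2m(F,v)+2m(U,G)+2\tilde m(U,F). \tag{3.7}
$$
Since $(-imE\Phi)(U,U)=\partial_xb(u,u)$, identity (3.3) gives
$$
L\partial_x\tilde u=v_x-u-t\,\partial_xb_3(u,u,u)+2m(U,Lu)-(Em)(U,U). \tag{3.8}
$$

## 4. The bootstrap

Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Frequencies $\lambda,\mu,\nu$ range over $\{1,\frac12,\frac14,\dots\}$. Put $P_{\le\lambda}=\chi(D/\lambda)$ for $\lambda<1$, and $P_{\le1}=I$. Let $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}=\varphi_\lambda(D)$ and $f_\lambda=P_\lambda f$. Thus $f_1$ contains all high frequencies. For $\lambda<1$, derivatives act boundedly on $f_\lambda$.

Fix $\ell$ so that (2.2) holds for all symbols introduced so far, and let $k=2\ell+s_0+4$. The letter $r$ denotes any integer bounded in terms of $k$. Only finitely many values of $r$ are used, and $n$ is large compared with all of them.

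We choose $M$ large, then $\theta$ small, then $\epsilon_*\le\theta^4$ small. We write $C_0$ for constants independent of $M$. Implicit constants may depend on $M$, but not on $\theta$, $\epsilon$ or $T$.

Let $1+T\le\theta^3\epsilon^{-3}$. Then on $[0,T]$,
$$
\epsilon\le\theta\kappa,\qquad t\le\kappa^{-3},\qquad \int_0^T\epsilon\kappa^2\,dt\le3\theta. \tag{4.1}
$$
Assume on $[0,T]$ that $\|v\|_2\le1$ and
$$
\|U\|_\infty+\sup_\lambda\lambda^{-1/2}\|u_\lambda\|_2+\kappa^{-3/2}\sup_\lambda\lambda^{1/2}\|u_\lambda\|_{W^{k,\infty}}+\sum_\lambda\lambda^{1/2}\|v_\lambda\|_{H^{k+2}}\le M\epsilon. \tag{4.2}
$$
These quantities are continuous in time by §2.3, and they are at most $C_0\epsilon$ at $t=0$. We will prove that $\|v\|_2\le\frac12$ and that (4.2) holds with $C_0$ in place of $M$.

**Bounds for $u$.** Bernstein's inequality and (4.2) give
$$
\|u_\lambda\|_{W^{k,\infty}}\lesssim\epsilon\min(\lambda,\kappa^{3/2}\lambda^{-1/2}). \tag{4.3}
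$$
The sum over $\lambda$ is $O(\epsilon\kappa)$, so Proposition 4 applies and $\|u\|_{H^n}\le C_0\epsilon$. We also have $\|u_1\|_{W^{r,\infty}}\lesssim\|u_1\|_\infty^{2/3}\|u\|_{H^n}^{1/3}$. Together with Lemma 3, this gives
$$
\begin{gathered}
\|U\|_{W^{r,\infty}}\lesssim\epsilon,\qquad\|u\|_{W^{r,\infty}}\lesssim\epsilon\kappa,\\
\|F\|_{H^r}\lesssim\epsilon^2\kappa,\qquad\|F\|_{W^{r,\infty}}\lesssim\epsilon^2\kappa^2,\qquad\|F_3\|_{H^r}\lesssim\epsilon^3\kappa^2.
\end{gathered} \tag{4.4}
$$
By (4.1), the corrections in (3.4) satisfy
$$
\|tb(u,u)\|_{H^r}\lesssim\theta^2,\qquad\|tb(u,u)\|_{W^{r,\infty}}\lesssim\theta\epsilon,\qquad\|tb_3(u,u,u)\|_{H^r}\lesssim\theta\epsilon^2. \tag{4.5}
$$
Hence $\|Lu\|_{H^k}\lesssim1$ and
$$
\|v_x\|_{H^{k+1}}+\|v\|_{W^{k,\infty}}+\|Lu\|_{W^{k,\infty}}\lesssim\epsilon. \tag{4.6}
$$

**Higher derivatives of $v$.** We have $\|\langle x\rangle u\|_{H^{s_0}}\lesssim1+t\epsilon\lesssim\epsilon^{-2}$. The equation $\mathcal PLu=L\partial_xF$ and (2.4) then show that $Lu$, and hence $v$, is $O(\epsilon^{-5})$ in $H^{\lfloor n/3\rfloor}$. Interpolating with $\|v_x\|_2\lesssim\epsilon$ gives
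$$
\|v_x\|_{H^r}\lesssim\epsilon^{3/4}. \tag{4.7}
$$
In particular $\|Lu\|_{H^r}\lesssim1$ and $\|\langle x\rangle u\|_{H^r}\lesssim1+t\epsilon$.

**The remainder.** In $H^r$, the first line of (3.6) is $O(\epsilon^2\kappa^2)$. By (4.4) and (2.3), the second line is $O(\epsilon^3\kappa^3(1+t\epsilon))$, which is also $O(\epsilon^2\kappa^2)$. Therefore
$$
\|\mathcal R\|_{H^r}\lesssim\epsilon^2\kappa^2,\qquad\|G\|_{H^1}\lesssim\epsilon^2\kappa,\qquad\|G\|_{H^r}\lesssim\epsilon^{7/4}\kappa. \tag{4.8}
$$
Integrating the second bound in time, and using (4.5) and (4.7), gives
$$
\|v\|_2+\|Lu\|_{H^r}\lesssim\theta^2. \tag{4.9}
$$
This improves the assumption $\|v\|_2\le1$.

## 5. The $L^2$ estimates

### 5.1. Bilinear bounds

A direct estimate in the next lemma would lose a logarithm. The bound on $Lu$ removes the loss.

**Lemma 7.** For $a\in\{q,b,d\}$ and all $\mu$,
$$
\|P_\mu a(u,u)\|_{H^\ell}+\|F_\mu\|_{H^\ell}\lesssim\epsilon^2\kappa^{3/2}(1+\kappa/\mu)^{1/4}. \tag{5.1}
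$$
There are $\gamma_\mu(t)\ge0$ with $\sum_\mu\gamma_\mu\lesssim\epsilon$ such that
$$
\|G_\mu\|_{H^\ell}\lesssim\epsilon^2\kappa^{3/2}(1+\kappa/\mu)^{1/4}+\epsilon\kappa\mu^{1/2}\gamma_\mu. \tag{5.2}
$$

*Proof.* The function $P_\mu a(u,u)$ is the sum over $\nu\gtrsim\mu$ of $I_\nu=P_\mu a(u_\nu,u_{\le\nu})$ and of the analogous terms with $u_{\le\nu/2}$. By (2.2) and (4.2),
$$
\|I_\nu\|_{H^\ell}\lesssim\epsilon\kappa^{3/2}\nu^{-1/2}\cdot\epsilon\nu^{1/2}=\epsilon^2\kappa^{3/2}.
$$
This suffices for $\nu=1$ and for the boundedly many $\nu<32\mu$.

Let $32\mu\le\nu<1$. By Lemma 5(a), $(\xi_1^2-\xi_2^2)a=e\Delta_2$ with $e\in\mathcal O$. So $I_\nu=(\Delta_2h)(u,u)$, where
$$
h=\frac{e\,\varphi_\mu(\xi)\varphi_\nu(\xi_1)\chi(\xi_2/\nu)}{\xi\,(2\xi_1-\xi)}.
$$
In the variables $(\xi,\xi_1)$ this is a bump function of size $(\mu\nu)^{-1}$ at scales $\mu$ and $\nu$. The derivative $\partial_2-\partial_1$ annihilates $\xi$. Thus the kernels of $h$ and $(\partial_2-\partial_1)h$ have $L^1$ norms $O(\mu^{-1}\nu^{-1})$ and $O(\mu^{-1}\nu^{-2})$. By (3.2) and (4.6),
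$$
t\|I_\nu\|_2\lesssim\frac{\|Lu\|_\infty+\nu^{-1}\|u_{\le2\nu}\|_\infty}{\mu\nu}\,\|u_{\le2\nu}\|_2\lesssim\epsilon^2\mu^{-1}\nu^{-1/2}.
$$
Combining the two bounds, and using only the first if $t\le1$, we get
$$\|I_\nu\|_{H^\ell}\lesssim\epsilon^2\kappa^{3/2}\big(\kappa^{3/2}\mu^{-1}\nu^{-1/2}\big)^{1/6}.$$
Summing in $\nu$, and using (4.4) for $F_3$, proves (5.1).

For (5.2) it remains to estimate $P_\mu q(u,\partial_xv_\nu)$. If $\nu\ge16\mu$, we may replace $u$ by $u_{>\nu/8}$. The term is then $O(\epsilon\kappa^{3/2}\nu^{1/2}\|v_\nu\|_{H^{k+2}})$, and these terms sum to $O(\epsilon^2\kappa^{3/2})$. If $\nu\le8\mu$, the term is $O(\epsilon\kappa\nu\|v_\nu\|_{H^{k+2}})$. So we take $\gamma_\mu=\mu^{-1/2}\sum_{\nu\le8\mu}\nu\|v_\nu\|_{H^{k+2}}$. ∎

**Lemma 8.** Let $a\in\{m,\tilde m,Em\}$, let $f,f'\in\{U,v\}$, and let $\lambda<1$. For any $g\in H^\ell$,
$$
\|P_\lambda a(f,f')\|_2\lesssim\epsilon^2\lambda^{-1/2}, \tag{5.3}
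$$
$$
\|P_\lambda a(f,g_\mu)\|_2\lesssim\epsilon\min(\lambda/\mu,\mu/\lambda)^{1/2}\|g_\mu\|_{H^\ell}, \tag{5.4}
$$
$$
\|P_\lambda a(U,g_\mu)\|_2\lesssim\epsilon(\kappa/\mu)^{3/2}\|g_\mu\|_{H^\ell}\qquad\text{if }\mu\ge16\lambda. \tag{5.5}
$$

*Proof.* By (4.2), (4.4) and (4.6),
$$
\|f\|_{W^{k,\infty}}\lesssim\epsilon,\qquad\|f_{>\nu}\|_{H^k}\lesssim\epsilon\nu^{-1/2},\qquad\|U_{>\nu}\|_{W^{k,\infty}}\lesssim\epsilon(\kappa/\nu)^{3/2}. \tag{5.6}
$$
Since $P_\lambda a(f_{\le\lambda/16},f'_{\le\lambda/16})=0$, this gives (5.3).

For (5.4) and (5.5) there are three cases.

* If $\lambda/16<\mu<16\lambda$, put $f$ in $L^\infty$.
* If $\mu\le\lambda/16$, replace $f$ by $f_{>\lambda/8}$, put it in $L^2$, and use $\|g_\mu\|_\infty\lesssim\mu^{1/2}\|g_\mu\|_2$.
* If $\mu\ge16\lambda$, replace $f$ by $f_{>\mu/8}$. Putting both factors in $L^2$ and using $\|P_\lambda\|_{L^1\to L^2}\lesssim\lambda^{1/2}$ gives (5.4). Putting $U_{>\mu/8}$ in $L^\infty$ gives (5.5). ∎

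### 5.2. Low frequencies

For $\lambda\ge\kappa$ we have
$$
\sum_\mu\min(\lambda/\mu,\mu/\lambda)^{1/2}(1+\kappa/\mu)^{1/4}\lesssim1. \tag{5.7}
$$
We claim that
$$
\sum_{\lambda<\kappa}\lambda^{1/2}\big(\|F_\lambda\|_2+\|G_\lambda\|_2\big)+\sum_{\kappa\le\lambda<1}\lambda^{-1/2}\big(\|P_\lambda\mathcal P\tilde u\|_2+\|P_\lambda\mathcal P\tilde v\|_2\big)\lesssim\epsilon^2\kappa^2. \tag{5.8}
$$
The first sum is bounded directly by Lemma 7. In the second sum we use (3.7). The terms $\partial_xF_3$ and $\mathcal R_x$ contribute $O(\epsilon^2\kappa^2)$, because the derivative gives a factor $\lambda$. By (5.4) and (5.7), the terms containing $F$, and the first part of the bound (5.2) for $G$, contribute
$$\sum_{\lambda\ge\kappa}\lambda^{-1/2}\epsilon^3\kappa^{3/2}\lesssim\epsilon^3\kappa.$$
By (5.4) and (5.5), the second part of (5.2) contributes
$$
\epsilon^2\kappa\sum_\mu\gamma_\mu\Big(\sum_{\lambda>\mu/16}(\mu/\lambda)^{1/2}+\sum_{\kappa\le\lambda\le\mu/16}(\mu/\lambda)^{1/2}(\kappa/\mu)^{3/2}\Big)\lesssim\epsilon^3\kappa.
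$$
Since $\epsilon\le\kappa$, this proves (5.8).

Fix $\lambda<1$. While $\kappa(t)>\lambda$, we apply Duhamel's formula in $L^2$ to $u_\lambda$ and $\partial_xv_\lambda$. From the time when $\kappa=\lambda$ onward, we apply it to $\tilde u_\lambda$ and $\tilde v_\lambda$. By (5.3), each switch between the two pairs of variables costs $O(\epsilon^2\lambda^{-1/2})$, and switches occur only if $\lambda\ge\kappa(T)$. Multiplying by $\lambda^{-1/2}$ and using (5.8) and (4.1), we obtain
$$
\begin{aligned}
\sup_{\lambda<1}\lambda^{-1/2}\|u_\lambda\|_2+\sum_{\lambda<1}\lambda^{1/2}\|v_\lambda\|_{H^{k+2}}
&\le C_0\epsilon+O\Big(\int_0^T\epsilon^2\kappa^2dt+\sum_{\lambda\ge\kappa(T)}\frac{\epsilon^2}{\lambda}\Big)\\
&\le C_0\epsilon+O(\theta\epsilon).
\end{aligned} \tag{5.9}
$$

### 5.3. High frequencies

Let $J=\langle D\rangle^{k+1}P_1$, and define
$$
\Lambda(f;g,h)=\langle J^2g_x,m(f,h)\rangle+\langle J^2h_x,m(f,g)\rangle.
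$$
Let $\xi_0,\xi_1,\xi_2$ be the frequencies of $g,f,h$. Up to a constant, the symbol of $\Lambda$ on the plane $\xi_0+\xi_1+\xi_2=0$ is
$$
\xi_0J(\xi_0)^2m^{\sigma_0}_{\sigma_1\sigma_2}(\xi_1,\xi_2)+\xi_2J(\xi_2)^2m^{\sigma_2}_{\sigma_1\sigma_0}(\xi_1,\xi_0).
$$
It vanishes at $\xi_1=0$. Indeed, if $\sigma_0=\sigma_2$, the two terms cancel because $m$ is even. If $\sigma_0\ne\sigma_2$, each term has a factor $\xi_1$ by Lemma 5(b). Hence $\Lambda$ is a trilinear form in $(f_x,g,h)$ with symbol in $\mathcal O$.

Split $g$ and $h$ using $P_{\le1/8}$. The low-low part of $\Lambda$ vanishes. Applying (2.2) to the other parts gives, for some $r$ depending only on $k$,
$$
|\Lambda(f;g,h)|\lesssim\|f_x\|_{W^{r,\infty}}\|g_x\|_{H^r}\|h_x\|_{H^r}+\|f_x\|_{H^r}\big(\|g_x\|_2\|h\|_\infty+\|g\|_\infty\|h_x\|_2\big). \tag{5.10}
$$
We also have $\|J^2\tilde m(U,U)\|_2\lesssim\|\tilde m(u,U)\|_{H^r}\lesssim\epsilon^2$. So the modified energy
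$$
\mathcal E=\tfrac12\|Jv_x\|_2^2+\Lambda(U;v,v)+\langle J^2v_x,\tilde m(U,U)\rangle
$$
equals $\frac12\|Jv_x\|_2^2+O(\epsilon^{5/2})$. By (3.7),
$$
\frac{d\mathcal E}{dt}=\langle v_x,J^2(\mathcal R_x+2\tilde m(U,F))\rangle+\langle G_x,J^2\tilde m(U,U)\rangle+\Lambda(F;v,v)+2\Lambda(U;v,G).
$$
By (4.4)–(4.8), the first two terms are $O(\epsilon^3\kappa^2+\epsilon^4\kappa)$. By (5.10), the last two are $O(\epsilon^{7/2}\kappa^2+\epsilon^4\kappa)$. Thus $|d\mathcal E/dt|\lesssim\epsilon^3\kappa^2$, and
$$\|v_1\|_{H^{k+2}}^2\le C_0\epsilon^2+O(\theta\epsilon^2).$$
We combine this with (5.9) and $\|u\|_{H^n}\le C_0\epsilon$. For $\theta$ small,
$$
\sup_\lambda\lambda^{-1/2}\|u_\lambda\|_{H^{k+1}}+\sum_\lambda\lambda^{1/2}\|v_\lambda\|_{H^{k+2}}\le C_0\epsilon. \tag{5.11}
$$

## 6. Pointwise bounds and proof of Theorem 1

### 6.1. Dyadic decay

We show that
$$
\|u_\lambda\|_{W^{k,\infty}}\le C_0\epsilon\kappa^{3/2}\lambda^{-1/2}. \tag{6.1}
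$$
If $t\le1$ or $\lambda<\kappa$, this follows from (5.11) and Bernstein's inequality. So let $t\ge1$ and $\lambda\ge\kappa$.

For $f$ with frequencies in the support of $\varphi_\lambda$, we have the linear estimate
$$
\|f\|_{W^{k,\infty}}\le C_0t^{-1/2}\lambda^{-1}\big(\|f\|_{H^{k+1}}+\|L\partial_xf\|_{H^{k+1}}\big). \tag{6.2}
$$
To prove it, let $g=e^{it\sigma\omega}\widehat{f^\sigma}$, so that $|\widehat{L\partial_xf^\sigma}|=|(\xi g)'|$. On a dyadic annulus $|\xi|\sim N$ we have $|\omega''|\sim N\langle N\rangle^{-5/2}$. By van der Corput's lemma and Cauchy–Schwarz, this annulus contributes at most
$$C_0t^{-1/2}N^{-1}\langle N\rangle^{k+5/4}\big\||g|+|(\xi g)'|\big\|_{L^2(|\xi|\sim N)}.$$
Summing over the relevant annuli gives (6.2).

We apply (6.2) to $f=\tilde u_\lambda$, using (3.8). After applying $P_\lambda$, every nonlinear term in $\tilde u$ and in (3.8) is $O(\theta\epsilon\lambda^{1/2})$ in $H^{k+1}$:

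* The terms $m(U,U)$ and $(Em)(U,U)$ are $O(\epsilon^2\lambda^{-1/2})$. For $\lambda<1$ this is (5.3). For $\lambda=1$, differentiate once and use (2.2).
* The term containing $b_3$ is $O(\theta\epsilon^2)$, by (4.5).
* For $\lambda=1$, the term $m(U,Lu)$ is $O(\theta^2\epsilon)$, by (4.9).
* For $\lambda<1$, write $Lu=v-tb(u,u)-tb_3(u,u,u)$. Then (5.1), (5.3), (5.4), (5.7) and (4.5) give
$$\|P_\lambda m(U,Lu)\|_2\lesssim\epsilon^2\lambda^{-1/2}+t\epsilon^3\kappa^{3/2}+\theta\epsilon^3\lesssim\theta\epsilon\lambda^{1/2}.$$

By (5.11), $u_\lambda$ and $\partial_xv_\lambda$ have norm at most $C_0\epsilon\lambda^{1/2}$ in $H^{k+1}$. The commutator $[L\partial_x,P_\lambda]$ is a uniformly bounded multiplier supported where $|\xi|\sim\lambda$. So (6.1) holds for $\tilde u_\lambda$.

It remains to estimate $P_\lambda m(U,U)$ in $W^{k,\infty}$. For $\lambda<1$ it is $O(\epsilon^2(\kappa/\lambda)^{3/2})$, by (5.6). For $\lambda=1$ it is bounded by
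$$\|m(u,U)\|_{W^{k,\infty}}\lesssim\epsilon^2\kappa\le\epsilon^{3/2}\kappa^{3/2}.$$
Both bounds are $O(\theta\epsilon\kappa^{3/2}\lambda^{-1/2})$. This proves (6.1).

### 6.2. Closing the bootstrap

Fix $t$ and a dyadic $\lambda\in(\kappa(t)/4,\kappa(t)/2]$. Since $\omega(\xi)-\xi$ vanishes to third order at zero, for $0\le s\le t$ each component of $e^{-is\Omega}P_{\le\lambda}$ is a translation composed with convolution by a kernel of $L^1$ norm at most $C_0$. From $\mathcal PU=F$, (4.4) and (4.1) we get
$$\|U_{\le\lambda}(t)\|_\infty\le C_0\epsilon+O(\theta\epsilon).$$
By (6.1), $\|U_{>\lambda}(t)\|_\infty\le C_0\epsilon$.

Together with (5.11) and (6.1), this proves (4.2) with a constant $C_0$ independent of $M$. Take $M=2C_0$. By continuity and Proposition 4, the solution exists and satisfies all the above bounds for $1+t\le\theta^3\epsilon^{-3}$.

### 6.3. The Airy profile

It remains to prove (1.2), and we may assume $t\ge1$. Fix $x_0$ and $\sigma$, and put $y=\sigma x_0-t$, so that $|y|\ge\big||x_0|-t\big|$. For $j\in\{0,1\}$ and $\Theta\in\{1,1/c\}$, let
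$$A_\lambda=|\partial_x^j\Theta(D)u^\sigma_\lambda(x_0)|.$$
We must show that $\sum_\lambda A_\lambda\lesssim\epsilon\kappa^{1+j}Z^{(2j-1)/4}$.

On the support of $\varphi_\lambda$ we have $1-\omega'\sim\lambda^2$ and $0<1-\omega'<1$. Call $\lambda$ *stationary* if $-3t/2\le y<0$ and $C_1^{-1}t\lambda^2\le|y|\le C_1t\lambda^2$, where $C_1$ is a large constant. There are boundedly many stationary $\lambda$. For each of them $Z\sim1+\lambda^2/\kappa^2$, and (4.3) gives the required bound.

For every other $\lambda$, on the support of $\varphi_\lambda$,
$$|x_0-t\sigma\omega'|=|y+t(1-\omega')|\gtrsim|y|+t\lambda^2.$$
With $h=(i\xi)^j\Theta\varphi_\lambda/(x_0-t\sigma\omega')$ we have the identity
$$\partial_x^j\Theta(D)u_\lambda^\sigma(x_0)=\big(h(D)Lu^\sigma+ih'(D)u^\sigma\big)(x_0).$$
The kernels of $\langle\xi\rangle^{-4}h$ and $\lambda\langle\xi\rangle^{-4}h'$ have $L^1$ norm $O(\lambda^j/(|y|+t\lambda^2))$. So (4.3) and (4.6) give
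$$
A_\lambda\lesssim\epsilon\lambda^j\min\big(\lambda,(|y|+t\lambda^2)^{-1}\big).
$$
Splitting the sum at $\lambda=\kappa$ gives $O(\epsilon\kappa^{1+j})$. This suffices if $j=1$ or $Z\le2$.

If $j=0$ and $Z>2$, then $|y|\gtrsim Z/\kappa$, and so $(|y|+t\lambda^2)^{-1}\lesssim\kappa^2Z^{-1/2}\lambda^{-1}$. Splitting the sum at $\lambda=\kappa Z^{-1/4}$ gives $O(\epsilon\kappa Z^{-1/4})$. Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

We rescale to a weak solution of KdV with Dirac initial data, and then use the Lax operator [La].

By the symmetry $(\eta,w)(x)\mapsto(\eta,-w)(-x)$, we may assume $\mathfrak m=\int(\eta_*+w_*)>0$. Fix $C$ and $\tau_*$. Suppose that, along a sequence $\epsilon\to0$, (1.2) holds at all times $t\le\tau_*\epsilon^{-3}$ at which the solution exists. We will bound $\tau_*$ in terms of $C$ and $\mathfrak m$.

By Proposition 4, the solutions exist up to time $\tau_*\epsilon^{-3}$, with $\|u\|_{H^n}\lesssim\epsilon$. The kernel of $c(D)$ is integrable against $\langle x\rangle$, so $u^\pm$ satisfy (1.2) with a constant $C'$ depending only on $C$. In particular $\|u_x\|_\infty\lesssim\epsilon\kappa^{3/2}$, and interpolation gives $\|u_x\|_{W^{r,\infty}}\lesssim\epsilon\kappa^{5/4}$. Writing $q=q(0,0)+\xi_1a_1+\xi_2a_2$ with $a_j\in\mathcal O$, and using Lemma 3, we get
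$$
\|F\|_\infty\lesssim\epsilon^2\kappa^2,\qquad F^+=\sum_{\sigma,\sigma'}q^+_{\sigma\sigma'}(0,0)u^\sigma u^{\sigma'}+O(\epsilon^2\kappa^{9/4}). \tag{7.1}
$$

Put $t=\tau\epsilon^{-3}$ and $f_\epsilon^\pm(\tau,y)=\epsilon^{-2}u^\pm(t,t+y/\epsilon)$. Then
$$
|f_\epsilon^\pm|\le C'\tau^{-1/3}Z^{-1/4},\qquad|\partial_yf_\epsilon^\pm|\le C'\tau^{-2/3}Z^{1/4}, \tag{7.2}
$$
and $Z\to1+\tau^{-1/3}|y|$ locally uniformly for $\tau>0$.

**The left-moving part vanishes.** Fix $\tau>0$ and $\varphi\in C_c^\infty$. For $0\le s\le\epsilon^{-2}$ let
$$I(s)=\epsilon^{-1}\int u^-(t-s,x)\,\varphi(\epsilon(x-t-s))\,dx.$$
By (2.1), $(\partial_t-\partial_x)u^-=i(\omega(D)-D)u^-+F_x^-$. Moving the operators onto $\varphi$, and using (7.1) and (7.2), gives $|I'(s)|\lesssim\epsilon^3$. At $s=\epsilon^{-2}$ we have $Z\gtrsim\epsilon^{-1}$ on the support of the integrand, so $|I(\epsilon^{-2})|\lesssim\epsilon^{1/4}$. Thus $I(0)=\int f_\epsilon^-(\tau)\varphi\,dy\to0$. By the derivative bound in (7.2), $f_\epsilon^-(\tau,\cdot)\to0$ locally uniformly.

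**The KdV limit.** For $\varphi\in C_c^\infty$,
$$
\frac{d}{d\tau}\int f_\epsilon^+\varphi\,dy=\int\Big(f_\epsilon^+\cdot i\epsilon^{-3}\big(\omega(\epsilon D)-\epsilon D\big)\varphi-\epsilon^{-4}F^+\varphi'\Big)dy.
$$
The right side is $O(\tau^{-1/3}+\tau^{-2/3})$. Combined with (7.2), this gives local equicontinuity. So a subsequence of $f_\epsilon^+$ converges locally uniformly on $(0,\tau_*]\times\mathbb R$ to a function $f$.

We have $i\epsilon^{-3}(\omega(\epsilon D)-\epsilon D)\varphi\to\varphi'''/6$ in $L^1$, and $f_\epsilon^+(0)\to\mathfrak m\delta_0$ weakly. By (7.1) and dominated convergence,
$$
\int f(\tau)\varphi\,dy=\mathfrak m\varphi(0)+\int_0^\tau\!\!\int\Big(\tfrac16f\varphi'''+\tfrac38f^2\varphi'\Big)dy\,d\tau'. \tag{7.3}
$$
By density this holds for all $\varphi\in W^{3,1}$. The limit satisfies (7.2) with $Z=1+\tau^{-1/3}|y|$. Hence $f(\tau)$ is locally Lipschitz, vanishes at infinity, and depends continuously on $\tau>0$ in $L^\infty$.

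**The bottom of the spectrum does not increase.** Let $\lambda(\tau)$ be the bottom of the spectrum of $-\partial_y^2-\frac34f(\tau)$. It is continuous in $\tau$. If $\lambda(\tau)<0$, it is an eigenvalue with a real, normalized, exponentially decaying eigenfunction $g$. The function $\varphi=g^2$ lies in $W^{3,1}$, and the eigenvalue equation gives
$$
\varphi'''=-(3f+4\lambda)\varphi'-\tfrac32f_y\varphi,\qquad\int f\varphi'\,dy=0.
$$
Therefore $\int f\varphi'''=-\frac94\int f^2\varphi'$. So the inner integral in (7.3) vanishes at time $\tau$ for this $\varphi$. Using $g$ as a trial function at time $\tau'$, we find
$$
\lambda(\tau')\le\lambda(\tau)-\tfrac34\int\big(f(\tau')-f(\tau)\big)g^2\,dy=\lambda(\tau)+o(|\tau'-\tau|).
$$
Thus $\lambda$ is nonincreasing once it is negative. By (7.3),
$$
\limsup_{\tau\to0}\lambda(\tau)\le\inf_{g\in C_c^\infty,\ \|g\|_2=1}\Big(\int g_y^2\,dy-\tfrac34\mathfrak m\,g(0)^2\Big)=-\frac{9\mathfrak m^2}{64}.
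$$
It follows that
$$-\tfrac34C'\tau_*^{-1/3}\le\lambda(\tau_*)\le-\frac{9\mathfrak m^2}{64}.$$
This is impossible if $\tau_*>\big(16C'/(3\mathfrak m^2)\big)^3$, which proves Theorem 2. ∎
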